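# Kink collisions are inelastic: the φ⁴ and φ⁶ models at every speed, and a characterization of sine-Gordon

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in the φ⁶ model, in the φ⁴ model and in every symmetric double-well model, a solution that is a pure two-kink as $t\to-\infty$ is never a pure multi-kink as $t\to+\infty$. This holds at every positive relative speed. For an arbitrary smooth potential with nondegenerate vacua we prove a dichotomy: either the potential is the sine-Gordon potential on the relevant interval, or the speeds of elastic collisions can accumulate only at the speed of light. We also prove that pure multi-kinks are unique, without assuming a rate of convergence.

## 1. Introduction

### 1.1 Setting

Consider
$$\Box\phi+U'(\phi)=0,\qquad \Box=\partial_t^2-\partial_x^2. \tag{1}$$
Throughout, $U\in C^\infty(\mathbb R)$ and $U\ge0$. Every zero $\omega$ of $U$ (a *vacuum*) is assumed to have positive mass $m(\omega)=U''(\omega)^{1/2}$. Solutions are strong solutions in the energy space. The main examples are
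$$U=\phi^2(1-\phi^2)^2\ \ (\phi^6),\qquad U=\tfrac14(1-\phi^2)^2\ \ (\phi^4),\qquad U=1-\cos\phi\ \ (\text{sine-Gordon}).$$

A *kink* is an increasing or decreasing solution of $H''=U'(H)$ joining two adjacent vacua. Its rest energy is $M=\int H'^2$. Since $H'^2=2U(H)$, near each end $H(\xi)-\omega$ is a smooth function of $e^{-m(\omega)|\xi|}$ with a simple zero at $0$. The operator $L=-\partial_\xi^2+U''(H)$ is nonnegative, and $0$ is an isolated simple eigenvalue with eigenfunction $H'$.

Take a chain of vacua $\omega_0,\dots,\omega_N$, kinks $H_j$ from $\omega_{j-1}$ to $\omega_j$ (arbitrarily translated), and rapidities $\theta_1>\dots>\theta_N$. Put $m_j=m(\omega_j)$ and
$$\xi_j=x\cosh\theta_j-t\sinh\theta_j,\qquad \tau_j=t\cosh\theta_j-x\sinh\theta_j,$$
$$K=\omega_0+\sum_{j=1}^N\big(H_j(\xi_j)-\omega_{j-1}\big).$$
A solution is an *incoming $N$-kink* with profile $K$ if
$$\|(\phi-K,\ \partial_t\phi-\partial_tK)(t)\|_{H^1\times L^2}\to0\qquad(t\to-\infty). \tag{2}$$
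It is an *outgoing $N$-kink* if $\phi(-t,x)$ is an incoming one. For $N=2$, the *relative rapidity* is $\theta=\theta_1-\theta_2>0$, and the relative speed is $\tanh\theta$.

### 1.2 Previous results

In sine-Gordon, incoming two-kinks are also outgoing. A folklore conjecture says that collisions are inelastic in the non-integrable models; see Jendrej, Kowalczyk and Lawrie [7]. There is extensive numerical evidence, for example [1, 6]. To my knowledge, inelasticity had not been proved for any model (1) at any speed.

For two slow φ⁶ kinks, Moutinho described the long-time dynamics in [11]. In [12] he proved that at small speed $v$ the collision is elastic up to an error $O(v^k)$ for every $k$. He states there that its inelasticity is an open problem.

Chen and Jendrej [2] constructed multi-kinks and proved uniqueness among exponentially converging solutions. Uniqueness under (2) alone is also listed as open in [12]. Friederich [5] treats a polynomial decay class for Klein–Gordon multi-solitons.

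For other equations, Martel and Merle proved inelasticity for the quartic gKdV equation in certain ranges of speeds (see [9] and its references) and for the 5D energy-critical wave equation [10]. Muñoz [13] treated general gKdV nonlinearities with small solitons.

### 1.3 New results

**Theorem A (every speed).** *Let $U$ be the φ⁶ potential, or any potential with exactly two vacua whose masses are equal, such as φ⁴. Then no incoming two-kink is an outgoing $N'$-kink, for any $N'\ge0$ and any outgoing speeds.*

This covers kink–kink and kink–antikink collisions. There is no smallness assumption and no hypothesis on internal modes or resonances.

For a general potential, fix a chain $\omega_0,\omega_1,\omega_2$. Call $\theta>0$ *elastic* if some incoming two-kink with this chain and relative rapidity $\theta$ is also an outgoing two-kink with the same pair of rest energies. Put $\Delta=|\omega_1-\omega_0|$. Let $\mathcal I$ be the closed interval between $\omega_0$ and $\omega_2$ if $\omega_0\ne\omega_2$, and let $\mathcal I=[\omega_0-\Delta,\omega_0+\Delta]$ if $\omega_0=\omega_2$.

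**Theorem B (characterization of sine-Gordon).** *Exactly one of the following holds.*

1. *On $\mathcal I$ we have $U(\phi)=A\big(1-\cos\frac{2\pi(\phi-\omega_0)}{\Delta}\big)$ for some $A>0$, and every $\theta>0$ is elastic.*
2. *For every $\Theta<\infty$, only finitely many $\theta\in(0,\Theta]$ are elastic.*

So for every real-analytic potential other than a rescaled and translated sine-Gordon potential, all sufficiently slow collisions are inelastic. So are all collisions outside a discrete set of speeds.

**Theorem C (unconditional uniqueness).** *If (2) holds, then the convergence is exponential, and $\phi$ is the only incoming $N$-kink with profile $K$.*

**Scope.** Inelasticity here means the nonexistence of solutions that are pure in both time directions, as in [9]. Remark 2 weakens the notion of purity. We do not prove a lower bound on the radiated energy, and we do not treat the zero-speed pairs of [7].

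### 1.4 The idea

We never solve the equation in the collision region. At fixed $t$, an incoming multi-kink has a complete expansion in exponentials as $x\to+\infty$. Some of them are free waves $e^{-m(x\cosh\beta-t\sinh\beta)}$. We call the set of their rapidities $\beta$ the *tail spectrum*. The incoming kinks determine its bottom. If the solution is also outgoing, the outgoing kinks determine its top. We show that these descriptions are incompatible.

The strategy of comparing incoming and outgoing tails is due to Martel and Merle for gKdV [9]. Section 2 uses localized energy–momentum functionals of a standard type (see [2, 5, 7]), together with a centre-of-energy identity and a sharp constant.

## 2. Proof of Theorem C

Reverse time, so that $t\to+\infty$ and the velocities satisfy $v_1<\dots<v_N$. Put $\gamma_j=(1-v_j^2)^{-1/2}$. Throughout this section $t$ is large, and $c,C>0$ may change from line to line. The densities
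$$e=\tfrac12(\phi_t^2+\phi_x^2)+U(\phi),\qquad p=-\phi_t\phi_x$$
satisfy $|p|\le e$ and
$$e_t+p_x=0,\qquad p_t+(e-2U)_x=0. \tag{3}$$

By the implicit function theorem there are $C^1$ shifts $y_j(t)\to0$ with the following property. With $h_j=H_j(\gamma_j(x-v_jt-y_j))$ and $K_y=\omega_0+\sum(h_j-\omega_{j-1})$,
$$\phi=K_y+g,\qquad \phi_t=-\sum_j v_j\partial_xh_j+g_1,\qquad \int g\,\partial_xh_j=0.$$
We have $d(t):=\|(g,g_1)\|_{H^1\times L^2}\to0$. Differentiating the orthogonality conditions gives $|\dot y|\le Cd$.

Let $\sqrt t\le R\le\varepsilon t$, where $\varepsilon$ is small and fixed. Put $I_j=\{|x-v_jt|\le R\}$.

**Lemma 1.** *Let $a,b$ be bounded functions with $a-|b|\ge c_0>0$. Assume that $(a,b)=a_j(1,v_j)$ on $I_j$, for constants $a_j$.*

*(i) Let $\alpha_j(u,u_1)$ be a linear functional given by integration against fixed exponentially decaying functions of $x-v_jt-y_j$. Assume it is nonzero on $(\partial_xh_j,-v_j\partial_x^2h_j)$. Then*
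$$Q(u,u_1):=\frac12\int a\big(u_1^2+u_x^2+U''(K_y)u^2\big)+2b\,u_1u_x\ \ge\ c\|(u,u_1)\|_{H^1\times L^2}^2-C\sum_j\alpha_j^2.$$

*(ii) The quantity $F=\int(ae-bp)\,dx-\sum_j a_jM_j/\gamma_j$ satisfies*
$$cd^2-Ce^{-cR}\le F\le Cd^2+Ce^{-cR}.$$

*Proof.* For a single kink $h$ and $(a,b)=(1,v)$, the integrand of $2Q$ is
$$(u_1+vu_x)^2+\gamma^{-2}u_x^2+U''(h)u^2.$$
This form is nonnegative, its kernel is spanned by $(h_x,-vh_{xx})$, and it is coercive on a complement. Hence it satisfies (i).

In general, choose $\eta_0^2+\dots+\eta_N^2=1$ with $|\partial_x\eta_j|\le C/R$. For $j\ge1$, take $\eta_j$ supported in $I_j$ and equal to $1$ on its middle half. Then
$$Q(u,u_1)=\sum_jQ(\eta_ju,\eta_ju_1)+O(R^{-1})\|(u,u_1)\|^2.$$
The terms with $j\ge1$ are positive multiples of single-kink forms, up to exponentially small errors. For $j=0$ the integrand is pointwise positive definite. This proves (i).

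For (ii), expand $F$ in $(g,g_1)$. The $j$-th moving kink is a critical point of $\int(e-v_jp)$, with critical value $M_j/\gamma_j$. Hence $F=Q(g,g_1)+O(d^3+e^{-cR})$. Now apply (i) with $\alpha_j=\int g\,\partial_xh_j=0$. ∎

**Step 1: $\int^\infty d^2\,dt<\infty$.** Take $R=\sqrt t$. Choose $\zeta\in C_c^\infty$ with $\zeta(r)=r$ for $|r|\le1$ and $-\varepsilon\le\zeta'\le1$. Set
$$B(t)=\sum_j v_j\gamma_j^2\int R\,\zeta\Big(\frac{x-v_jt}{R}\Big)e\,dx .$$
Write $\zeta_j'=\zeta'((x-v_jt)/R)$. The weights
$$a=1+\sum_j v_j^2\gamma_j^2\zeta_j',\qquad b=\sum_j v_j\gamma_j^2\zeta_j'$$
satisfy $a-|b|\ge\frac12$ for small $\varepsilon$, and $a_j=\gamma_j^2$. Moreover $\int e=\sum\gamma_jM_j=\sum a_jM_j/\gamma_j$. By (3),
$$-B'=F+O\big(t^{-1/2}d^2+e^{-c\sqrt t}\big)\ge cd^2-Ce^{-c\sqrt t}.$$
The error term comes from differentiating $R$, and its integrand vanishes on the $I_j$.

Also $|B|\le C+C\sqrt t\,d^2$, because $y$ is bounded. Thus $Y(t)=\int_{t_0}^td^2$ satisfies $Y\le C_1+C_1\sqrt t\,Y'$. If $Y$ ever exceeded $C_1$, it would grow at least like $e^{c\sqrt t}$. This contradicts $d\to0$.

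**Step 2: $d\le Ce^{-c\sqrt t}$.** Keep $R=\sqrt t$, and take $a=1$ and $b=\chi$. Here $\chi$ is continuous, equals $v_j$ on $I_j$, is affine in $x$ on the gaps between these intervals, and is constant on the two outer half-lines. On the gaps,
$$\chi_x=t^{-1}\big(1+O(t^{-1/2})\big),\qquad \chi_t=-\big(\chi+O(t^{-1/2})\big)\chi_x.$$
By (3) and $U\ge0$,
$$F'=-\int\big(\chi_tp+\chi_x(e-2U)\big)\ge-\frac{1+Ct^{-1/2}}{t}\int_{\rm gaps}(e-\chi p). \tag{4}$$

In each of the two outer quarters of $I_j$ there is a point where $g^2\le2d^2/R$. Integrate the Bogomolny inequality $e-v_jp\ge\gamma_j^{-1}\sqrt{2U(\phi)}\,|\phi_x|$ between these two points. This gives
$$\int_{I_j}(e-v_jp)\ge M_j/\gamma_j-Cd^2/R-Ce^{-cR}.$$
With Lemma 1(ii), we get $\int_{\rm gaps}(e-\chi p)\le(1+C/R)F+Ce^{-cR}$. Therefore
$$F'\ge-(t^{-1}+C_2t^{-3/2})F-Ce^{-c\sqrt t}.$$
For $\mu(t)=t\exp(-2C_2t^{-1/2})$ this gives $(\mu F)'\ge-Ce^{-c\sqrt t}$. By Step 1, $\mu F\to0$ along a sequence of times tending to infinity. Integrating up to these times gives $F\le Ce^{-c\sqrt t}$, and the claim follows.

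**Step 3: exponential decay.** Use the same construction with $R=\varepsilon t$. The identity in (4) gives
$$|F'|\le Ct^{-1}d^2+Ce^{-ct}\le C_3t^{-1}F+Ce^{-ct}.$$
By Step 2, $t^{C_3}F\to0$. Integrating $(t^{C_3}F)'$ from $t$ to infinity gives $F\le Ce^{-ct}$. So $d$, $\dot y$ and $y$ decay exponentially.

**Step 4: uniqueness.** This step recovers the uniqueness statement of [2]. Let $u$ be the difference of two solutions with profile $K$, and let $n=\|(u,u_t)\|_{H^1\times L^2}$. Then $n$ decays exponentially, and
$$\|\Box u+U''(K)u\|_{L^2}\le Ce^{-ct}n.$$
Take $Q=Q(u,u_t)$ with $y=0$ and the weights of Step 3. Since $(\partial_t+\chi\partial_x)U''(K)=O(e^{-ct})$, we have $|Q'|\le Cn^2/t$.

Let $\xi_j,\tau_j$ be the rest-frame coordinates of the $j$-th kink. Both $\psi_j=H_j'(\xi_j)$ and $\tau_j\psi_j$ solve the equation linearized at that kink. For these two functions, the pairing $\Omega(\psi)=\int(u_t\psi-u\psi_t)$ tends to zero and has derivative $O(e^{-ct}n)$.

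Since $\tau_j=t/\gamma_j-v_j\xi_j$, the functional $\alpha_j=\Omega(\tau_j\psi_j)-(t/\gamma_j)\Omega(\psi_j)$ has the form required in Lemma 1(i). Its value on $(\psi_j,\partial_t\psi_j)$ is $-\gamma_j\int\psi_j^2\ne0$. Hence
$$n(t)^2\le C\int_t^\infty\frac{n^2}{s}\,ds+C\Big(\int_t^\infty e^{-cs}n\,ds\Big)^2\le C_4\int_t^\infty\frac{n^2}{s}\,ds.$$
So $t^{C_4}\int_t^\infty n^2s^{-1}ds$ is nondecreasing. It also tends to $0$, and therefore $u=0$. ∎

**Remark 2.** Steps 1–3 need only that $d\to0$ and that $y$ is bounded. They then give exponential convergence to a profile with constant shifts. If instead $y=o(t^{1/2})$ and $d=o(t^{-1/2})$, then Step 1 is unnecessary and Steps 2–3 are unchanged. So Theorems A and B also hold when the outgoing kinks are allowed time-dependent shifts of either kind.

## 3. The complete expansion of an incoming multi-kink

Let $N\ge2$, and let $\phi$ be an incoming $N$-kink defined on $\Pi=\{z=(t,x):t\le1\}$. Since $\phi$ is bounded, we may modify $U$ outside a compact interval and assume that $U''$ is bounded.

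### 3.1 Rays, sectors and series

Put $(\tau_0,\xi_0)=(x,-t)$ and $(\tau_{N+1},\xi_{N+1})=(-x,t)$. Put $H_0=\omega_0$, $H_{N+1}=\omega_N$, $V_j=U''(H_j)$ and $L_j=-\partial_\xi^2+V_j$. The rays
$$\Gamma_j=\{\xi_j=0,\ \tau_j\le0\},\qquad 0\le j\le N+1,$$
are the kink trajectories and the two halves of the $x$-axis. They divide $\{t\le0\}$ into sectors
$$S_j=\{\xi_j\ge0\ge\xi_{j+1}\},\qquad 0\le j\le N.$$
On $S_j$ use the coordinates $r=\xi_j$ and $s=-\xi_{j+1}$. The sets $\tilde S_j=\Pi\cap\{r,s\ge-1\}$ cover $\Pi$ outside a bounded set.

A smooth function *has an expansion at $+\infty$* if $f(r)\sim\sum_i p_i(r)e^{-a_ir}$, and the same holds after termwise differentiation. Here the $p_i$ are polynomials. The *rates* $a_i$ are real, and only finitely many lie below any bound. Expansions at $-\infty$ are defined in the same way, using $e^{-a_i|r|}$.

Let $\mathcal A$ be the set of smooth functions $u$ on $\Pi$ such that, for every $j$ and every $A$,
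$$u=\sum_{i=1}^{n}f_i(r)g_i(s)+O(e^{-A(r+s)})\quad\text{on }\tilde S_j. \tag{5}$$
Here the $f_i,g_i$ are smooth on $[-1,\infty)$ and have expansions with nonnegative rates. For functions in $\mathcal A$, all $O$-bounds are meant to hold for every derivative as well. The set $\mathcal A$ is an algebra and is closed under differentiation. It contains each $H_j(\xi_j)$, and every smooth function of it.

Expanding both factors in (5) and letting $A\to\infty$ gives the *sector series*
$$\sum_\ell P_\ell(z)e^{\ell(z)}.$$
The $P_\ell$ are polynomials, and the $\ell$ are linear forms with $\ell\le0$ on $S_j$.

Expanding only one factor gives the *ray series*
$$u\sim\sum_{\lambda\ge0}e^{\lambda\tau_j}u_{j,\lambda}(\tau_j,\xi_j)\qquad(\tau_j\to-\infty,\ \xi_j\text{ bounded}),$$
whose coefficients are polynomial in $\tau_j$. The series obtained from the two sides of $\Gamma_j$ agree on the overlap, by uniqueness of asymptotic expansions. Formula (5) gives the following rule.

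> **Matching.** The expansion of $e^{\lambda\tau_j}u_{j,\lambda}$ as $\xi_j\to+\infty$ consists exactly of those terms of the series on $S_j$ whose exponent has $\tau_j$-coefficient $\lambda$. The same holds as $\xi_j\to-\infty$, with $S_{j-1}$.

Choose generators of the rays: $z_j=(-1,-\tanh\theta_j)$ for $1\le j\le N$, and $z_{N+1}=-z_0=(0,\,2\max_j e^{|\theta_j|})$. The *order* of the $\lambda$-term on $\Gamma_j$ is $\lambda|\tau_j(z_j)|$. Let $\operatorname{ord}_ju$ be the least order of a nonzero term, or $\infty$ if there is none. Thus $e^\ell$ has order $-\ell(z_j)$ on $\Gamma_j$.

We need four facts.

**(F1)** *If $u\in\mathcal A$ and $\operatorname{ord}_ju\ge a>0$ for all $j$, then $u=O(e^{-ca|z|})$, where $c>0$ is independent of $a$ and $u$.*

Take $A$ large in (5). The terms of low rate in $s$ cancel identically, so $u$ is bounded by a polynomial times $e^{-c'as}$. Likewise it is bounded by a polynomial times $e^{-c'ar}$. Take the geometric mean of these two bounds.

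**(F2)** *If $u\in\mathcal A$, $u-K=O(e^{-c|z|})$ and $G$ is smooth, then $G(u)\in\mathcal A$.*

This is clear for polynomial $G$. After subtracting an interpolating polynomial, we may assume that $G$ vanishes to order $2n$ at $\omega_0,\dots,\omega_N$. Then
$$G(u)=\sum_{j=1}^N\sum_{i<n}\frac{G^{(i)}(H_j(\xi_j))}{i!}\big(u-H_j(\xi_j)\big)^i+O(e^{-c'n|z|}).$$
Indeed, in a thin cone around $\Gamma_j$, the $j$-th inner sum approximates $G(u)$ by Taylor's formula. Outside this cone that sum is $O(e^{-c'n|z|})$. Outside all the cones, so is $G(u)$. Since $n$ is arbitrary, (F2) follows.

**(F3)** *Let $1\le j\le N$ and $\lambda>0$. Put $\mu_+=(m_j^2+\lambda^2)^{1/2}$ and $\mu_-=(m_{j-1}^2+\lambda^2)^{1/2}$. If $f$ has expansions at both ends, then $(L_j+\lambda^2)w=f$ has a solution with expansions at both ends. Its rates at $\pm\infty$ are at least the minimum of $\mu_\pm$ and the rates of $f$ there.*

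A nonzero constant-coefficient differential operator maps $e^{-a\xi}\mathbb R[\xi]$ onto itself. So at each end we can solve formally, without lowering the least rate. Truncate the formal solution at a high rate, and remove the error by solving a Volterra equation from infinity. The result is independent of the truncation, because a homogeneous solution with sufficiently fast decay is zero.

This gives solutions $w_\pm$ with the required expansion at $\pm\infty$. It also gives homogeneous solutions $u_\pm\sim e^{\mp\mu_\pm\xi}$ with expansions at $\pm\infty$. These are independent, because $L_j+\lambda^2>0$. So we can choose $c_\pm$ such that $w:=w_++c_+u_+=w_-+c_-u_-$.

**(F4)** *There is $\delta>0$, independent of $\lambda>0$ and $1\le j\le N$, such that the order of $e^{\lambda\tau_j\mp\mu_\pm\xi_j}$ on $\Gamma_{j\pm1}$ exceeds its order on $\Gamma_j$ by at least $\delta$.*

For $\ell=\lambda\tau_j-\mu_+\xi_j$ we have $-\ell(0,1)\ge\mu_+e^{-|\theta_j|}\ge m_je^{-|\theta_j|}$. If $j<N$, then $z_{j+1}-z_j$ is a positive multiple of $(0,1)$, which gives the claim. If $j=N$, then $-\ell(z_{N+1})\ge2\mu_+\ge\lambda+m_N$, while $-\ell(z_N)\le\lambda$. The other side is symmetric.

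### 3.2 The expansion

**Proposition 3.** *To $\phi$ are associated ray series and sector series that satisfy the matching rule and have the following properties.*

*(a) Every exponent in the series on $S_j$ is nonpositive on $S_j$.*

*(b) The series on $\Gamma_j$ has the form*
$$H_j(\xi_j)+\sum_{\lambda\in\Lambda_j}e^{\lambda\tau_j}f_{j,\lambda}(\tau_j,\xi_j),\qquad f_{j,\lambda}\ne0,$$
*where $\Lambda_j\subset(0,\infty)$ has finitely many elements below any bound. This series solves (1) formally.*

*(c) For each fixed $t\le1$, the series on $S_N$ is an asymptotic expansion of $\phi(t,x)$ as $x\to+\infty$. It has only finitely many terms below any given rate in $x$.*

*Proof.* **Approximate solutions.** Decrease $\delta$ so that $K-H_j$ and $\Box K+U'(K)$ have order at least $\delta$ on $\Gamma_j$, for every $j$. Starting from $\phi_1=K$, we construct $\phi_n\in\mathcal A$ such that on every ray
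$$\operatorname{ord}\big(\Box\phi_n+U'(\phi_n)\big)\ge n\delta,\qquad \operatorname{ord}(\phi_{n+1}-\phi_n)\ge n\delta. \tag{6}$$

To pass from $\phi_n$ to $\phi_{n+1}$, we make one correction for each $j=0,\dots,N+1$ in turn. Let $\psi$ be the current approximation and $E=\Box\psi+U'(\psi)$. By (F1) and (F2), $E\in\mathcal A$. Let $E^j$ be the finite sum of the terms of order less than $(n+1)\delta$ in its series on $\Gamma_j$. We solve
$$(\Box+V_j)w=-E^j$$
by a finite sum of terms $e^{\lambda\tau_j}\tau_j^iw_{\lambda,i}(\xi_j)$ with the same values of $\lambda$.

For $1\le j\le N$, this is done by (F3) and descending induction on $i$. For $j=0$ and $j=N+1$, the variable $\xi_j$ ranges over a half-line. There the one-ended construction in (F3) suffices, and it does not lower any least rate.

Let $\sigma$ be smooth, with $\sigma=0$ on $(-\infty,1]$ and $\sigma=1$ on $[2,\infty)$. Add to $\psi$ the function
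$$\tilde w=\sigma(\xi_{j-1})\,\sigma(-\xi_{j+1})\,w,$$
omitting the undefined factor when $j=0$ or $j=N+1$. By matching, (F3) and (F4), we have $\tilde w\in\mathcal A$ and
$$\operatorname{ord}_j\tilde w\ge n\delta,\qquad \operatorname{ord}_i\tilde w\ge\min\{\operatorname{ord}_iE,\ (n+1)\delta\}\quad(i=j\pm1).$$
On all other rays $\tilde w$ has infinite order.

On $\Gamma_j$ the new residual has the same series as
$$(E-E^j)+\big(U'(\psi+\tilde w)-U'(\psi)-V_j\tilde w\big),$$
so its order is at least $(n+1)\delta$. On any other ray $\Gamma_i$, its order is at least $\min\{\operatorname{ord}_iE,(n+1)\delta\}$. Thus each correction improves one ray and preserves the earlier improvements. This proves (6).

By (6), each coefficient of the series of $\phi_n$ is eventually independent of $n$. The limiting series satisfy matching, (a) and (b).

**Comparison with $\phi$.** Put $\rho=|x|/2-t$. By (F1), the residual $E_n$ of $\phi_n$ is $O(e^{-A_n\rho})$ with $A_n\to\infty$. Consider the equation
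$$u(t,x)=-\frac12\iint_{|x'-x|\le t-t'}\big(E_n+U'(\phi_n+u)-U'(\phi_n)\big)\,dx'\,dt'.$$
In the domain of integration, $\rho(t',x')\ge\rho(t,x)+(t-t')/2$. Hence $\frac12\iint$ has operator norm at most $4/A_n^2$ for the norm $\sup_\Pi e^{A_n\rho}|u|$.

For large $n$, the contraction principle gives a solution $u$. Both $u$ and its first derivatives are $O(e^{-A_n\rho})$. So $\phi_n+u$ is an incoming $N$-kink with profile $K$. By Theorem C it equals $\phi$. Therefore
$$|\phi-\phi_n|\le C_ne^{-A_n\rho}\quad\text{on }\Pi .$$
In particular, the series on $\Gamma_{N+1}$ is an asymptotic expansion of $\phi(t,x)$ as $x\to+\infty$.

It remains to identify this series with the series on $S_N$. Its terms have the form $x^ie^{-\lambda x}g(t)$. Use induction on $\lambda$ and descending induction on $i$. By (b), $g''+(m_N^2-\lambda^2)g$ is a finite combination of functions $t^le^{at}$ with $a$ real. Hence so is $g$: an oscillating homogeneous part is impossible, because $g$ has an expansion at $-\infty$. So $g$ equals its expansion, and matching gives (c). ∎

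## 4. The tail spectrum

**Definition.** The *tail spectrum* $\operatorname{Sp}(\phi)$ is the set of $\beta\in\mathbb R$ such that
$$\exp\big(-m_N(x\cosh\beta-t\sinh\beta)\big)$$
has a nonzero polynomial coefficient in the series on $S_N$. That coefficient is the *amplitude* of $\beta$.

By Proposition 3(c), the spectrum and the amplitudes are determined by the restriction of $\phi$ to $|t|\le1$. Consequently, if $\phi$ is both incoming and outgoing, with at least two kinks in each direction, then
$$\operatorname{Sp}\big(\phi(-t,x)\big)=-\operatorname{Sp}(\phi), \tag{7}$$
and corresponding constant amplitudes are equal.

We will use the identity
$$-(x\cosh\beta-t\sinh\beta)=\tau_j\sinh(\beta-\theta_j)-\xi_j\cosh(\beta-\theta_j). \tag{8}$$
Together with matching, it gives
$$\beta\in\operatorname{Sp}(\phi)\ \Longrightarrow\ m_N\sinh(\beta-\theta_N)\in\Lambda_N\cup\{0\}. \tag{9}$$

Call $\lambda\in\Lambda_j$ *free* if the leading coefficient $f$ of $f_{j,\lambda}$, as a polynomial in $\tau_j$, solves $(L_j+\lambda^2)f=0$. By Proposition 3(b), $\lambda$ is free whenever it is not a sum of two or more elements of $\Lambda_j$.

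**Lemma 4 (transmission).** *Let $\lambda\in\Lambda_N$ be free, with leading coefficient $f$. Then $f\sim c_\pm e^{-\mu_\pm\xi}$ as $\xi\to\pm\infty$, with $c_+c_->0$. Moreover:*

*(i) $\theta_N+\operatorname{arsinh}(\lambda/m_N)\in\operatorname{Sp}(\phi)$.*

*(ii) $m_{N-1}\sinh\big(\theta_N-\theta_{N-1}+\operatorname{arsinh}(\lambda/m_{N-1})\big)\in\Lambda_{N-1}\cup\{0\}$.*

*Proof.* The form $\lambda\tau_N+\mu_+\xi_N$ is positive at $(0,1)\in S_N$. By Proposition 3(a), $f$ therefore has no growing component at $+\infty$. So $f\sim c_+e^{-\mu_+\xi}$ with $c_+\ne0$.

If $f(\xi_*)=0$, then $f\mathbf 1_{\xi>\xi_*}$ would be a nonzero $H^1$ function on which the quadratic form of $L_N+\lambda^2$ vanishes. This is impossible, so $f$ has constant sign. For the same reason, $f$ cannot decay at $-\infty$. Hence $f\sim c_-e^{-\mu_-\xi}$ there, with $c_+c_->0$.

Matching at $+\infty$ gives (i). Matching at $-\infty$ shows that the exponent $\lambda\tau_N-\mu_-\xi_N$ occurs on $S_{N-1}$. By (8), its $\tau_{N-1}$-coefficient is the number in (ii). Matching on $\Gamma_{N-1}$ gives (ii). ∎

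**Lemma 5 (bottom of the spectrum).** *The two smallest elements of $\operatorname{Sp}(\phi)$ are*
$$\theta_N\qquad\text{and}\qquad\theta_N+\operatorname{arsinh}\Big(\frac{m_{N-1}}{m_N}\sinh(\theta_{N-1}-\theta_N)\Big).$$
*Their amplitudes are constants, with the signs of $\omega_{N-1}-\omega_N$ and $\omega_{N-2}-\omega_{N-1}$ respectively.*

*Proof.* By (9), the spectrum lies in $[\theta_N,\infty)$. The tail of $H_N$ gives the element $\theta_N$, with the stated sign.

Let $\kappa=m_{N-1}\sinh(\theta_{N-1}-\theta_N)$. By matching with $H_{N-1}$, the coefficient of $e^{-m_{N-1}\xi_{N-1}}$ on $S_{N-1}$ is a constant $c_*$ with the sign of $\omega_{N-2}-\omega_{N-1}$. By (8) and matching, $\kappa\in\Lambda_N$.

The least element of $\Lambda_N$ is free, so Lemma 4(ii) shows that it is at least $\kappa$. Hence it equals $\kappa$. Since $c_-\neq0$ and $c_*$ is constant, $f_{N,\kappa}$ has degree zero in $\tau_N$, and $c_-=c_*$. Lemma 4 and (9) now give the claim. ∎

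Suppose that $\phi$ is also an outgoing $N'$-kink, with $N'\ge2$. Let $\beta'$ be the rapidity of its rightmost outgoing kink, and $\omega'$ the vacuum on the left of that kink. Let $\theta'>0$ be the relative rapidity of the two rightmost outgoing kinks. By (7) and Lemma 5, the two **largest** elements of $\operatorname{Sp}(\phi)$ are
$$\beta'\qquad\text{and}\qquad\beta'-\operatorname{arsinh}\Big(\frac{m(\omega')}{m_N}\sinh\theta'\Big), \tag{10}$$
and the amplitude of $\beta'$ has the sign of $\omega'-\omega_N$.

From now on $N=2$. Put
$$\kappa=m_1\sinh\theta,\qquad\Lambda=\Lambda_1\cup\Lambda_2,\qquad Z=\operatorname{Sp}(\phi)-\theta_2,$$
$$T(\lambda)=m_1\sinh\big(\theta+\operatorname{arsinh}(\lambda/m_1)\big)=\lambda\cosh\theta+\sqrt{m_1^2+\lambda^2}\,\sinh\theta.$$
Let $\mathcal F$ be the smallest family of functions of $\theta\in\mathbb R$ that contains $0$ and is closed under addition and under $T$. All its members are real-analytic on $\mathbb R$.

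For $\theta>0$ and $\lambda\geq0$ we have $T(\lambda)\ge\lambda+\kappa$. So a member of $\mathcal F$ built with $n$ applications of $T$ is at least $n\kappa$ for $\theta>0$. For each $n$ there are only finitely many such members.

**Lemma 6.** *Every element of $\Lambda$ is the value at $\theta$ of a member of $\mathcal F$. Moreover, $\Lambda\cap(0,2\kappa]\subset\{\kappa,2\kappa\}$.*

*Proof.* An element of $\Lambda$ is either a sum of smaller elements or free. In the second case it equals $T(\lambda')$ for a smaller $\lambda'\in\Lambda\cup\{0\}$. This follows from Lemma 4(ii), or from its mirror image under $x\mapsto-x$. Induction gives the first claim. The second follows from $T(0)=\kappa$ and $T(\kappa)=m_1\sinh2\theta>2\kappa$. ∎

## 5. Proof of Theorem A

Suppose an incoming two-kink is outgoing, with rapidities $\theta_1'<\dots<\theta'_{N'}$. All kinks of the model have the same rest energy. Conservation of energy and momentum therefore gives
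$$\sum_i e^{\pm\theta_i'}=e^{\pm\theta_1}+e^{\pm\theta_2}. \tag{11}$$
Multiplying these two identities gives $\sum_{i,j}\cosh(\theta_i'-\theta_j')=2+2\cosh\theta$. So $N'\ge2$ and, in the notation of (10),
$$\theta'=\theta\iff N'=2. \tag{12}$$

Let $b=\theta'_{N'}-\theta_2=\max Z$. In (11), move the term $i=N'$ to the right and multiply again. We obtain
$$(N'-1)^2\le3+2\cosh\theta-2\cosh b-2\cosh(\theta-b).$$
The right side equals $1$ at $b=\theta$ and is smaller than $1$ for $b>\theta$. Hence
$$b\le\theta,\qquad\text{and}\qquad b=\theta\ \Longrightarrow\ N'=2. \tag{13}$$

By Lemma 5, the two smallest elements of $Z$ are $0$ and
$$b_1=\operatorname{arsinh}\Big(\frac{m_1}{m_2}\sinh\theta\Big).$$
In particular $b_1\le b\le\theta$. There are three cases.

**Two vacua of equal mass.** Here $b_1=\theta$, so $b=b_1$. By Lemma 5, the amplitude of this element has the sign of $\omega_0-\omega_1$. By (10), it has the sign of $\omega'-\omega_2=\omega_1-\omega_0$. This is a contradiction.

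**φ⁶ with $\omega_2=0$.** Since $m(0)=\sqrt2$ and $m(\pm1)=2\sqrt2$, we have $m_1=2m_2$. Then $b_1>\theta$, a contradiction.

**φ⁶ with $\omega_2=\pm1$.** This case includes the kink–kink collision of [11, 12]. Here $\omega_1=\omega'=0$ and $m_2=2m_1$. So $b_1<\theta$ and $m_2\sinh\theta=2\kappa$. By (9), (13) and Lemma 6,
$$Z=\{0,b_1\}\qquad\text{or}\qquad Z=\{0,b_1,\theta\}.$$
By (10), the gap between the two largest elements of $Z$ is $\operatorname{arsinh}(\frac12\sinh\theta')$.

If $Z=\{0,b_1\}$, this gives $\theta'=\theta$. By (12), $N'=2$. Then (11) gives $\theta_2'=\theta_1$, so $b=\theta$. This contradicts $b=b_1<\theta$.

If $Z=\{0,b_1,\theta\}$, then (13) and (12) give $\theta'=\theta$. Hence $\theta-b_1=b_1$, that is,
$$\sinh\tfrac\theta2=\tfrac12\sinh\theta=\sinh\tfrac\theta2\,\cosh\tfrac\theta2 .$$
This is false for every $\theta>0$. ∎

## 6. Proof of Theorem B

Suppose first that $U$ has the stated form on $\mathcal I$. Rescale and translate so that $U=1-\cos\phi$ on $\mathcal I=[-2\pi,2\pi]$. Let $v=\tanh(\theta/2)$ and $\gamma=\cosh(\theta/2)$. The classical solutions
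$$\pm4\arctan\frac{v\sinh\gamma x}{\cosh\gamma vt},\qquad \pm4\arctan\frac{\sinh\gamma vt}{v\cosh\gamma x}$$
take values in $\mathcal I$. They show that every $\theta$ is elastic.

Conversely, let $\mathcal E\subset(0,\Theta]$ be an infinite set of elastic rapidities. We must show that $U$ has the stated form. After passing to an infinite subset, we may assume that the outgoing chain $\omega_0,\omega',\omega_2$ is the same for all $\theta\in\mathcal E$.

### Step 1: the spectrum has two elements

If $\omega_0\ne\omega_2$, then $\omega'=\omega_1$. If $\omega_0=\omega_2$, then all four rest energies are equal. In both cases, the left and right outgoing kinks have rest energies $M_1$ and $M_2$. Conservation of energy and momentum gives $\theta'=\theta$ and
$$\max Z=b(\theta):=\log\frac{M_2+M_1e^\theta}{M_2+M_1e^{-\theta}}.$$
By (10), the second largest element of $Z$ is
$$b_*(\theta):=b(\theta)-\operatorname{arsinh}\Big(\frac{m(\omega')}{m_2}\sinh\theta\Big).$$

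By (9) and Lemma 6, for each $\theta\in\mathcal E$ we have $m_2\sinh b_*(\theta)=f(\theta)$ for some $f\in\mathcal F$. Since $b_*\le2\theta$, this value is at most $C_\Theta\kappa$. So only finitely many $f$ can occur, and one of them occurs for infinitely many $\theta$. By analyticity, $m_2\sinh b_*\equiv f$ on $\mathbb R$.

As $\theta\to\infty$, $b_*$ stays bounded, while every nonzero member of $\mathcal F$ tends to infinity. Hence $b_*\equiv0$, that is,
$$\sinh b(\theta)\equiv\frac{m(\omega')}{m_2}\sinh\theta.$$
The limits $\theta\to\infty$ and $\theta\to0$ give
$$\frac{m(\omega')}{m_2}=\frac{M_1}{M_2}=\frac{2M_1}{M_1+M_2}.$$
So $M_1=M_2$, $m(\omega')=m_2$, and
$$Z=\{0,\theta\}\qquad(\theta\in\mathcal E). \tag{14}$$
Lemma 5 now gives $m_1=m_2$. The same argument applies to $\phi(t,-x)$. So $m_0=m_1$, and the spectrum of $\phi(t,-x)$ also has two elements. Rescale $(t,x)$ so that all these masses equal $1$.

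### Step 2: the first two terms on $\Gamma_2$

Fix $\theta\in\mathcal E$. Write
$$\kappa=\sinh\theta,\qquad k=\cosh\theta,\qquad \mu=\sqrt{1+4\kappa^2}=\sqrt{4k^2-3}.$$
After discarding finitely many $\theta$, we may assume that $2k,2\mu\notin\mathbb Z$. We drop the index $2$ from $H,V,L,\xi,\tau$.

By Lemma 4(i), (14) and their mirror images, $\kappa$ is the only free element of $\Lambda_1$ or $\Lambda_2$. Hence $\Lambda\subset\kappa\mathbb N$.

We have $-\xi_1=\kappa\tau_2-k\xi_2$ and $\xi_2=\kappa\tau_1+k\xi_1$. Matching on both rays therefore shows that every exponent on $S_1$ has the form
$$-i\xi_1+n\xi_2=i\kappa\tau+(n-ik)\xi,\qquad i,n\in\mathbb Z_{\ge0}.$$
Let $f_i$ be the coefficient of $e^{i\kappa\tau}$ on $\Gamma_2$. It follows that
$$\text{the expansion of }f_i\text{ at }-\infty\text{ contains only the exponentials }e^{(n-ik)\xi},\ n\in\mathbb Z_{\ge0}. \tag{15}$$

By the proof of Lemma 5, $f_1=f_1(\xi)$ is a nonzero solution of $(L+\kappa^2)f_1=0$ that decays at $+\infty$. The function $f_2$ is also independent of $\tau$, since otherwise $2\kappa$ would be free. So
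$$(L+4\kappa^2)f_2=-\tfrac12U'''(H)f_1^2. \tag{16}$$
If the least rate of $f_2$ at $+\infty$ were below $2k$, then (16) would force it to be $\mu$ or $-\mu$. The first is excluded by (14), and the second by Proposition 3(a). Thus
$$\text{all rates of }f_2\text{ at }+\infty\text{ are at least }2k. \tag{17}$$

### Step 3: the kink is reflectionless

We have $V\sim1+\sum_{n\ge1}V_n^\pm e^{\mp n\xi}$ at $\pm\infty$. For $k\in\mathbb C\setminus\frac12\mathbb Z$, the equation $J''=(V-1+k^2)J$ has unique solutions with
$$J_\pm(k,\xi)\sim e^{-k\xi}\sum_{n\ge0}a_n^\pm(k)e^{\mp n\xi}\qquad(\xi\to\pm\infty),$$
where
$$a_0^\pm=1,\qquad n(n\pm2k)\,a_n^\pm=\sum_{i=1}^nV_i^\pm a_{n-i}^\pm. \tag{18}$$
They are constructed as in (F3). For $k$ in a bounded set, a single truncation suffices, and the Volterra series converges uniformly once the denominators in (18) are cleared. So $J_\pm$ are meromorphic in $k\in\mathbb C$, with poles only in $\frac12\mathbb Z$, and the expansions are locally uniform.

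Let $k=\cosh\theta$ with $\theta\in\mathcal E$. Then $f_1$ is a nonzero multiple of $J_+(k)$. By (15) and $2k\notin\mathbb Z$, it has no $J_-(-k)$ component in the basis $J_-(k),J_-(-k)$. So the Wronskian of $J_+(k)$ and $J_-(k)$ vanishes on an infinite bounded set, and hence identically. Therefore
$$J_+(k,\cdot)=A(k)J_-(k,\cdot), \tag{19}$$
where $A$ is meromorphic and is holomorphic outside $\frac12\mathbb Z$. For imaginary $k$, this says that the potential $q=V-1$ is reflectionless.

We use the classical description of such potentials [3, 8]. *Let $q$ be real and reflectionless, with $\int(1+\xi^2)|q|<\infty$. Let $-k_1^2<\dots<-k_n^2$, with $k_i>0$, be the eigenvalues of $-\partial_\xi^2+q$. Then there are $c_i>0$ such that*
$$q=-2(\log D)'',\qquad D=\sum_{S\subset\{1,\dots,n\}}\ \prod_{i\in S}c_ie^{-2k_i\xi}\prod_{\substack{i,j\in S\\ i<j}}\Big(\frac{k_i-k_j}{k_i+k_j}\Big)^2 .$$

In our case $k_1=1$, because $H'$ is the ground state. The expansion of $q$ at $+\infty$ contains only integer powers of $X=e^{-\xi}$. Its leading term is a nonzero multiple of $e^{-2k_n\xi}$, so $k_n\ge\frac12$. All products of two or more exponentials in $\log D$ are then $O(X^2)$. So each $k_i<1$ contributes an uncancelled term $e^{-2k_i\xi}$, which forces $k_i=\frac12$.

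After a translation of $\xi$, only two possibilities remain:
$$D=1+X^2,\qquad\text{or}\qquad D=1+3X+3\nu X^2+\nu X^3\quad\text{with }\nu>0. \tag{20}$$
The second family contains the φ⁴ kink, at $\nu=1$.

### Step 4: the second family is impossible

For $s\in\mathbb C\setminus\{0\}$ put
$$k(s)=\tfrac14(s+3/s),\qquad \tilde k(s)=\tfrac12(s-3/s).$$
Then $2k+\tilde k=s$ and $\tilde k^2=4k^2-3$. Define
$$G(s,\xi)=U'''(H(\xi))\,J_+(k(s),\xi)^2\,J_+(\tilde k(s),\xi).$$
By (19), $G\sim e^{-s\xi}\sum_{n\ge0}G_n^\pm(s)e^{\mp n\xi}$ at $\pm\infty$. Define its finite-part integral by
$$\begin{aligned}
I(s)={}&\int_0^\infty\Big(G-\sum_{n<n_0}G_n^+e^{-(n+s)\xi}\Big)d\xi+\sum_{n<n_0}\frac{G_n^+}{n+s}\\
&+\int_{-\infty}^0\Big(G-\sum_{n<n_0}G_n^-e^{(n-s)\xi}\Big)d\xi+\sum_{n<n_0}\frac{G_n^-}{n-s},
\end{aligned}$$
where $n_0>|\operatorname{Re}s|$. This is independent of $n_0$ and meromorphic on $\mathbb C\setminus\{0\}$. For $s\notin\mathbb Z$, it is the difference of the constant terms in the expansions at $+\infty$ and $-\infty$ of any primitive of $G$.

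For $\theta\in\mathcal E$, take
$$s=2\cosh\theta-\mu=\frac{3}{2\cosh\theta+\mu}\in(0,1).$$
Then $k(s)=\cosh\theta$ and $\tilde k(s)=-\mu$. By (16), the function
$$W=f_2'\,J_+(-\mu)-f_2\,\partial_\xi J_+(-\mu)$$
is a nonzero multiple of a primitive of $G$. By (17), $W\to0$ at $+\infty$. By (15) and (19), its expansion at $-\infty$ contains only the exponentials $e^{(n-s)\xi}$, so it has no constant term. Hence $I(s)=0$.

These values of $s$ form an infinite set that is bounded and bounded away from $0$. Therefore $I\equiv0$.

Now consider $s=-2$, where $k=-\frac78$ and $\tilde k=-\frac14$. Neither lies in $\frac12\mathbb Z$. So the only possibly singular term of $I$ is $G_2^+/(s+2)$, and we conclude that
$$G_2^+(-2)=0. \tag{21}$$

We compute this coefficient for the second family in (20). From $V=1-2(\log D)''$,
$$V=1-6X+(36-24\nu)X^2+(144\nu-162)X^3+O(X^4).$$
The recurrence (18) gives the following values.

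| $k$ | $a_1^+(k)$ | $a_2^+(k)$ |
|---|---|---|
| $1$ | $-2$ | $6-3\nu$ |
| $-7/8$ | $8$ | $-24-48\nu$ |
| $-1/4$ | $-12$ | $36-8\nu$ |

We have $U'''(H)=V'/H'$, where $H'$ is a multiple of $J_+(1)$ and
$$V'=6X\big(1+(8\nu-12)X+(81-72\nu)X^2+O(X^3)\big).$$
By the first row, $U'''(H)$ is a nonzero constant times
$$1+(8\nu-10)X+(55-53\nu)X^2+O(X^3).$$
By the other two rows,
$$J_+(-\tfrac78)^2J_+(-\tfrac14)=X^{-2}\big(1+4X-(140+104\nu)X^2+O(X^3)\big).$$
So $G_2^+(-2)$ is a nonzero constant times
$$(55-53\nu)+4(8\nu-10)-(140+104\nu)=-125(1+\nu).$$
Since $\nu>0$, this contradicts (21).

(The inadmissible root $\nu=-1$ corresponds to the singular soliton of the integrable Tzitzéica, or Bullough–Dodd, equation. Condition (21) is analogous to the tree-level condition of no particle production in $S$-matrix theory [4].)

### Step 5: conclusion

We are left with $V=1-2\operatorname{sech}^2\xi$. So $H'=h\operatorname{sech}\xi$ for some $h\ne0$. From $U(H)=\frac12H'^2$ we obtain
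$$U(\phi)=\frac{h^2}{2}\sin^2\frac{\phi-\omega_1}{h}\quad\text{between }\omega_1\text{ and }\omega_2,$$
with $|\omega_2-\omega_1|=\pi|h|$ and $M_2=2h^2$.

By space reflection and time reversal, the same conclusion holds for the other incoming kink and for both outgoing kinks. All four have the same rest energy, and hence the same $|h|$. If $\omega_0\ne\omega_2$, this gives the stated form of $U$ on $\mathcal I$.

If $\omega_0=\omega_2$, consider the element $\theta_1$ of $\operatorname{Sp}(\phi)=\{\theta_2,\theta_1\}$. By Lemma 5, its amplitude has the sign of $\omega_0-\omega_1$. By (10), it has the sign of $\omega'-\omega_0$. So $\omega'$ and $\omega_1$ lie on opposite sides of $\omega_0$. The closed ranges of the incoming and outgoing kinks therefore cover $\mathcal I$, and $U$ again has the stated form. ∎
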